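\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{defn}{Definition}[section]
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lm}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\numberwithin{equation}{section}
\def\proof{\goodbreak\noindent{\bf Proof\quad}}
\def\endproof{{\ $\Box$}\bigskip}
\def\C{{\mathbb C}}\def\Q{{\mathbb Q}}\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}\def\P{{\mathbb P}}
\def\CC{{\cal C}}\def\CD{{\cal D}}\def\CE{{\cal E}}\def\CJ{{\cal J}}
\def\CT{{\cal T}}\def\CV{{\cal V}}\def\CW{{\cal W}}
\def\oti{\otimes}\def\la{\lambda}\def\ga{\gamma}\def\eps{\varepsilon}
\def\End{{\rm End}}\def\Hom{{\rm Hom}}\def\tr{{\rm tr}\,}
\def\Qp{\overline{\Q}_p}

\begin{document}

\begin{titlepage}
\vspace*{2cm}
\begin{center}
{\Large\bf Non-standard Quantum Groups and Integrality}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
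\end{center}
\vskip 1cm
{\leftskip=1.5cm \rightskip=1.5cm
\noindent
We prove that the braid group representations of every
finite-dimensional dualizable solution $R$ of the quantum Yang-Baxter
equation over $\C$ are integral: each eigenvalue of each braid is
integral over the ring $\Z[\mu_1^{\pm1},\ldots,\mu_l^{\pm1}]$, where the
$\mu_i$ are the eigenvalues of $PR$. No classical limit, Borel
subalgebra, semisimplicity or unitarity is assumed. In particular, if
the $\mu_i$ are roots of unity then the composition factors of these
representations are defined over rings of algebraic integers. The
theorem holds in any braided tensor category with a positive dimension
function. The proof combines a twistor deformation of braided categories
with harmonic maps to $p$-adic buildings.
\par}
\end{titlepage}
\setcounter{page}{2}

\section{Introduction}
\label{intro}

The braid group representations of the standard quantum groups $U_qg$
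can be written with entries which are Laurent polynomials, in a root of
$q$, with integer coefficients. This comes from Lusztig's integral form
\cite{Lus}, and it is what allows them to be specialized to roots of
unity and reduced modulo primes. The construction depends on the root
system, through divided powers of the root vectors.

A general solution $R$ of the quantum Yang-Baxter equation (QYBE) comes
with no such data. Majid and Rodr\'\i guez-Plaza \cite{MaPla} emphasized
that its quantum group need have neither a Borel subalgebra nor an
undeformed counterpart. They explained the Alexander-Conway solution by
relating it to $U_qgl(1|1)$, and proposed to look for the structure
behind the other non-standard families. For their solution integrality
is easy to see, because $PR$ obeys a quadratic relation and the braids
act through a Hecke algebra. This argument fails as soon as there are
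three eigenvalues, since the corresponding quotient of the group algebra
is infinite-dimensional on six or more strands.

In this paper we show that integrality holds for all dualizable
solutions over $\C$. If $\mu_1,\ldots,\mu_l$ are the eigenvalues of
$PR$, then {\em every eigenvalue of every braid, on any number of
strands, is integral over $\Z[\mu_1^{\pm1},\ldots,\mu_l^{\pm1}]$}. Thus
any further parameters, poles or denominators in the entries of $R$
disappear from the braid characters.

For the full twists this is the determinant argument of Anderson-Moore
and Vafa \cite{AndMoo,Vafa}. For other braids the results known to us
depend on a specific construction, such as Lusztig's form, the lattices
of Gilmer and Masbaum \cite{GilMas}, or a realization in the cohomology
of algebraic varieties \cite{BFM}. The closest general results are those
of Godfard \cite{God:hod,God:sem} on braided fusion categories. Using
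Ocneanu rigidity, he shows that their braid representations are
semisimple, carry Hodge structures and are defined over CM number
fields. Fusion categories are finite and semisimple, whereas the
category of an R-matrix is usually neither. The integrality theorem of
Esnault and Groechenig \cite{EsnGro} requires the individual local
system to be cohomologically rigid, which is not known here.

We begin in Section~\ref{braid} with the precise statement, and reduce
it to showing that certain $p$-adic representations are bounded. We
shall mainly study the braids in which one strand, the probe, moves
around the others.

In Section~\ref{twistor}, we construct a formal deformation of any
braided category with finite-dimensional morphism spaces. The idea of
deforming a braided category by non-abelian Hodge theory is Godfard's,
and the use of tangential base points follows the Galois action of
Drinfeld and Ihara \cite{Dri,Iha}. Because the twists are arbitrary we
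need Mochizuki's mixed twistor theory \cite{Moc:mix}, in the form used
by Bakker, Brunebarbe and Tsimerman \cite{BBT}.

In Section~\ref{duality}, we show that the existence of duals makes the
deformed characters symmetric under $\la\mapsto\la^{-1}$, where $\la$ is
the twistor parameter. This symmetry takes the place of Ocneanu
rigidity. It leads to integrality up to denominators, with denominators
which stay bounded when one strand carries an arbitrarily large simple
object.

In Section~\ref{energy}, we consider the holomorphic differentials given
by harmonic maps to buildings \cite{GroSch,BDDM} and determine their
limits when punctures collide. Section~\ref{integrality} then removes
the denominators. If the probe moves around a cable of $m$ strands, the
normalized differentials are polynomials in $m$. By
Section~\ref{duality} they are bounded in $m$, so they are constant, and
this forces them to vanish.

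\section{Braid representations of a dualizable R-matrix}
\label{braid}

Let $V$ be a finite-dimensional complex vector space, $P$ the flip on
$V\oti V$, and $R$ an invertible solution of
$R_{12}R_{13}R_{23}=R_{23}R_{13}R_{12}$. We call $R$ {\em dualizable} if
the partial transposes $R^{t_2}$ and $(R^{-1})^{t_2}$ are invertible.
In this case the FRT bialgebra $A(R)$ maps to a dual-quasitriangular
Hopf algebra, over which $V$ is a comodule with braiding $c_{V,V}=PR$
\cite{Lyu,Hay}. We use only the following features of the category of
finite-dimensional comodules.

\begin{defn}
A {\em braided tensor category} $\CC$ is a $\C$-linear abelian rigid
braided category with objects of finite length, finite-dimensional
morphism spaces and $\End(1)=\C$. A {\em dimension function} on $\CC$ is
a ring homomorphism $d$ from its Grothendieck ring to $\R$ which is
positive on simple objects.
\end{defn}

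For comodules $d$ is the dimension of the underlying vector space. For a
finite tensor category one can take the Frobenius-Perron dimension
\cite{EGNO}. Any object $V$ gives homomorphisms $\rho_n$ from the braid
groups $B_n$ to the finite-dimensional algebras $\End(V^{\oti n})$. By
the eigenvalues of an endomorphism we mean the roots of its minimal
polynomial.

\begin{thm}\label{main}
Let $V$ be an object of a braided tensor category with a dimension
function, for example the comodule defined by a dualizable R-matrix. Let
$\mu_1,\ldots,\mu_l$ be the eigenvalues of $c_{V,V}$. Then for all $n$
and all $\beta\in B_n$, the eigenvalues of $\rho_n(\beta)$ are integral
over
\[ \Lambda=\Z[\mu_1^{\pm1},\ldots,\mu_l^{\pm1}]\subset\C. \]
\end{thm}

The proof is completed in Section~\ref{integrality}. Let $Y_n$ be the
space of $n$ distinct ordered points of $\C$ modulo translations, with
fundamental group the pure braid group $P_n$. Number the points of
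$Y_{n+1}$ from $0$ to $n$. The fibres of the map forgetting the point
$0$ are the curves $\C\setminus\{z_1,\ldots,z_n\}$. We call their
fundamental group $F_n\subset P_{n+1}$ the {\em probe group}, and recall
that $P_{n+1}=F_n\rtimes P_n$. Given objects $X_0,\ldots,X_n$, the group
$P_{n+1}$ acts on $X_0\oti\cdots\oti X_n$. If all $X_i=V$, a positive
simple loop of the probe around $s$ punctures acts by a conjugate of the
double braiding of $V$ with $V^{\oti s}$.

\begin{lm}\label{prelim}
{\rm (i)} The eigenvalues of the double braiding of $V$ with $V^{\oti
s}$, and their inverses, are integral over $\Lambda$.

{\rm (ii)} If $X$ is simple then $\dim\End(V^{\oti a}\oti X)\le
(d(V)d(V^*))^a$.

{\rm (iii)} If $x\in\C$ is not integral over $\Lambda$, there are a
prime $p$ and a field isomorphism $\C\cong\Qp$ for which all
$|\mu_i|_p=1$ and $|x|_p>1$.
\end{lm}
\proof
(i) The full twist is central in $B_s$ and is a product of $s(s-1)$
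conjugates of the generator $\sigma_1$. On a composition factor of
$\End(V^{\oti s})$ of dimension $r$ it is therefore a scalar whose
$r$-th power is a monomial in the $\mu_i$. The double braiding is the
quotient of the commuting full twists on $s+1$ and $s$ strands.

(ii) This space is $\Hom((V^{\oti a})^*\oti V^{\oti a}\oti X,X)$. Its
dimension is at most the multiplicity of $X$ in the source, which we
bound by applying $d$.

(iii) The element $x^{-1}$ is not a unit of the finitely generated
domain $B=\Lambda[x^{-1}]$. It lies in a maximal ideal, whose residue
field is finite of some characteristic $p$. Since $B$ is flat over $\Z$,
the integral $\Qp$-points of ${\rm Spec}\,B$ reducing to this ideal form
a non-empty open set. By Baire's theorem, over a finite extension of
$\Q_p$, it contains a point lying on no proper subvariety defined over
$\Q$. This is an embedding of $B$, and it extends to an isomorphism
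$\C\cong\Qp$.
\endproof

We therefore fix an isomorphism $\C\cong\Qp$ for which the $\mu_i$ are
$p$-adic units. It suffices to prove that every $\rho_n$ has
$p$-adically bounded image.

\section{Twistor deformation of a braided category}
\label{twistor}

Let $Y$ be a smooth connected quasi-projective variety. A semisimple
complex local system $L$ on $Y$ has a tame, purely imaginary
pluriharmonic metric $h$, unique up to automorphisms of $L$
\cite{Sim:har,Moc:tame}. The flat connection is
$d_h+\theta+\theta^\dagger$, with $d_h$ unitary and $\theta$ the Higgs
field, and
\begin{equation}
\nabla_\la=d_h+\la^{-1}\theta+\la\theta^\dagger,\qquad\la\in\C^\times
\label{family}
\end{equation}
is flat as well. We write $L_\la$ for its local system. This
construction commutes with direct sums, duals and algebraic pull-backs.
For an arbitrary local system $L$ and a loop $\ga$ we put
\[ \chi_L(\la;\ga)=\tr\big(\ga\mid (L^{\rm ss})_\la\big), \]
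where $L^{\rm ss}$ is the semisimplification. This is holomorphic in
$\la$.

To deform $L$ itself we use the category $\CT(Y)$ of admissible, graded
polarizable, tame and purely imaginary variations of mixed twistor
structure. We quote four properties of it. For the first three see
\cite{Moc:mix} and the treatment of twistor structures on local systems
in \cite{BBT}. The fourth is the theory of limit structures and
nilpotent orbits, \cite{Moc:tame} and \cite[Chs.~8, 9]{Moc:mix}.

\begin{itemize}
\item[(T1)] $\CT(Y)$ is a rigid abelian tensor category with pull-back
functors, and $\CT({\rm pt})$ is the Tannakian category of mixed twistor
structures \cite{Sim:mix}. An object $\CV$ determines a holomorphic
family of local systems $\CV_\la$, compatibly with morphisms, tensor
products and pull-backs.
\item[(T2)] Every local system is $\CV_1$ for some $\CV$. If it is
semisimple, $\CV$ can be chosen to give the family (\ref{family}).
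\item[(T3)] The invariants $H^0(Y,\CV_1)$ are the fibre at $\la=1$ of a
constant subobject of $\CV$.
\item[(T4)] Let $Z$ be a stratum of a normal crossing boundary of $Y$
and $N_Z^\times$ its normal bundle with the boundary directions removed.
There is a tensor functor $\CT(Y)\to\CT(N_Z^\times)$, the nilpotent orbit
with its relative monodromy weight filtration. For $\la$ near $1$ it
induces the usual specialization of $\CV_\la$, that is, restriction to a
punctured tubular neighbourhood of $Z$. These functors are transitive
for successive strata.
\end{itemize}

Consider the partial compactification of $Y_n$ in which proper subsets
of the points may collide. The punctured normal bundle of the stratum
where $s$ given points collide is $Y_{n-s+1}\times Y_s$. Iterating, each
bracketed ordering $b$ of $1,\ldots,n$ gives a point with coordinates
$\pm1$ in $Y_2^{n-1}=(\C^\times)^{n-1}$, which is a tangential base
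point of $Y_n$ \cite{Del:gro}. Let $\Pi_n$ be the fundamental groupoid
on these base points. Its morphisms are the bracketed braids, and the
tubular neighbourhoods induce the operations $\circ_i$ of substituting a
braid for the $i$-th strand. Under composition, inversion, substitution
and relabelling, the $\Pi_n$ are generated by the half-turn $c$ in
$\Pi_2$ and the rebracketing $\alpha$ in $\Pi_3$. These obey the pentagon
and hexagon relations \cite{Dri,Iha}.

\begin{prop}\label{sharp}
To every local system $L$ on $Y_n$ and every $\ga:b\to b'$ in $\Pi_n$
one can assign a $\C[[t]]$-linear map $\ga^\sharp:L_b[[t]]\to
L_{b'}[[t]]$ with the following properties.

{\rm (i)} It equals $\ga$ modulo $t$, respects composition and
relabelling, and commutes with all morphisms of local systems.

{\rm (ii)} For a base point $a$, the map $(\ga\circ_ia)^\sharp$ on $L$
equals $\ga^\sharp$ on the restriction of $L$ along $-\circ_ia$. The
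same holds for $a\circ_i\ga$.

{\rm (iii)} If $\ga$ is a loop, $\tr\ga^\sharp$ is the Taylor series of
$\chi_L(1+t;\ga)$.
\end{prop}
\proof
On mixed twistor structures we have two fibre functors over $\C[[t]]$,
namely $H\mapsto H_1[[t]]$ and $H\mapsto H_{1+t}$, which agree modulo
$t$. Their tensor isomorphisms form a torsor under an affine group
scheme. In characteristic zero this torsor is an inverse limit of smooth
schemes with smooth surjective transition maps. The limit is countable,
since there are countably many simple objects and their ${\rm Ext}^1$
groups are finite-dimensional. By Hensel's lemma the identity lifts to a
tensor isomorphism $\tau$ of the two functors, which we fix.

By (T4), an object $\CV$ of $\CT(Y_n)$ has at each base point a mixed
twistor structure as its fibre. Transport along $\ga$ in $\CV_{1+t}$,
conjugated by $\tau$ at the two ends, defines $\ga^\sharp$ on $\CV_1$. It
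respects composition, relabelling, tensor products and morphisms in
$\CT(Y_n)$, and is the identity on constant objects.

Now let $\phi:\CV_1\to\CW_1$ be any morphism of local systems. By (T3)
there are a constant object $H$ with $H_1=\Hom(\CV_1,\CW_1)$ and an
evaluation morphism $H\oti\CV\to\CW$. On $H\oti\CV$ our map is
$1\oti\ga^\sharp$. Evaluating on $\phi\oti v$ gives
$\phi\ga^\sharp=\ga^\sharp\phi$. By (T2), $\ga^\sharp$ is therefore
defined on every local system, independently of the choice of $\CV$, and
(i) holds. Part (ii) follows from the transitivity in (T4). By
naturality, $\tr\ga^\sharp$ is additive in exact sequences, so (iii)
follows from the second sentence of (T2).
\endproof

For objects $X_1,\ldots,X_n$ of a braided category, write $X_b$ for
their tensor product ordered and bracketed according to $b$.

\begin{prop}\label{deform}
Let $\CD$ be a $\C$-linear braided category with finite-dimensional
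morphism spaces. Extend these spaces to $\C[[t]]$, keeping the same
tensor product functor. The result has a braided structure, equal to the
given one modulo $t$, in which a pure braid $\ga$ acts on every
finite-dimensional $\End(X_b)$-module by $\ga^\sharp$.
\end{prop}
\proof
For each object $U$, the assignment $a\mapsto\Hom(U,X_a)$ is a local
system on $Y_n$. By naturality in $U$ and Yoneda's lemma, $\ga^\sharp$
acts on these local systems as composition with an element of
$\Hom(X_b,X_{b'})[[t]]$, which we also call $\ga^\sharp$. It is natural
in the $X_i$. By Proposition~\ref{sharp}(ii), $(\ga\circ_ia)^\sharp$ is
$\ga^\sharp$ with a tensor product as its $i$-th argument. Also
$(a\circ_i\ga)^\sharp$ is $\ga^\sharp$ tensored with identities, because
tensoring with identities is a morphism of local systems.

Applying $\sharp$ to the pentagon and hexagon relations now shows that
$\alpha^\sharp$ and $c^\sharp$ obey them. The object $1$ remains a unit,
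since it is enough that $1\oti1\cong1$ and that tensoring with $1$ on
either side is an equivalence \cite[Sec.~2.1]{EGNO}. As $\alpha$ and $c$
generate, each $\ga$ acts in the new structure by $\ga^\sharp$. The
statement about modules holds for the regular module by construction,
and for its sums and quotients by naturality.
\endproof

\section{Duality and integrality up to denominators}
\label{duality}

In this section we need categories in which not all morphism spaces are
finite-dimensional. Call objects $X_1,\ldots,X_n$ of a $\C$-linear
braided category a {\em finite system} if they have duals and
$\End(\bigotimes_{i\in I}X_i)$ is finite-dimensional for every subset
$I$. The algebra $\End(X_b)$, with $P_n$ acting by left multiplication,
is then a local system on $Y_n$.

\begin{thm}\label{mirror}
For a finite system, the local system $L=\End(X_b)$ satisfies
\begin{equation}
\chi_L(\la;\ga)=\chi_L(\la^{-1};\ga)\qquad
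\hbox{for all $\la$ and $\ga$.}
\label{sym}
\end{equation}
\end{thm}
\proof
(i) We first pass to a category to which Proposition~\ref{deform}
applies. Let $\CW$ have as objects the bracketed words in $1$ and the
$2n$ letters $X_i,X_i^*$. Its morphisms are spanned, inside the given
category, by the composites and tensor products of structure
isomorphisms and evaluations $e_i:X_i^*\oti X_i\to1$. Call a word
reduced if none of the $2n$ letters is repeated. For a reduced word $W$,
the space $\Hom_\CW(W,1)$ is zero unless the letters occur in dual
pairs, so it is finite-dimensional.

Let $\CJ$ consist of those $f:W\to W'$ such that $\phi\circ(1_U\oti
f)=0$ for all words $U$ with $U\oti W$ reduced and all
$\phi\in\Hom_\CW(U\oti W',1)$. Morphisms of $\CW$ can only delete
letters, so $\CJ$ is a tensor ideal. There are finitely many reduced
words up to isomorphism, so $\CD=\CW/\CJ$ has finite-dimensional
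morphism spaces.

Let $\iota$ be the involution of $Y_n$ given by $z\mapsto-\bar z$. It
reverses bracketed orderings. The nested evaluation $e:X^*_{\iota b}\oti
X_b\to1$ is a duality in the original category. Consequently $\CJ$
contains no non-zero endomorphism of $X_b$ or of $X^*_{\iota b}$, and no
non-zero morphism $X^*_{\iota b}\oti X_b\to1$. We may regard such
morphisms of $\CD$ as morphisms of the original category.

(ii) In any braided category with morphisms $e_i$ one has
\begin{equation}
e\circ(\iota\ga\oti\ga)=e.
\label{slide}
\end{equation}
To see this, note that $\iota$ takes $\sigma_i$ to $\sigma_{n-i}^{-1}$,
so it is enough to treat one crossing. On $X^*\oti Y^*\oti X\oti Y$ we
can apply either $c_{X,Y}$ or $c_{X^*,Y^*}$ and then the nested
evaluation. By the hexagons and naturality of the braiding, both results
equal $(e_X\oti e_Y)(1\oti c_{X,Y^*}^{-1}\oti1)$.

Work in the original category with $A=\End(X_b)$ and
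$A'=\End(X^*_{\iota b})$. Let $f\mapsto f^*$ be the anti-isomorphism
$A\to A'$ defined by $e(f^*\oti1)=e(1\oti f)$. It makes the dual of the
$A$-module $L$ into an $A'$-module $L'$. By (\ref{slide}), $L'$ is the
local system $\iota^*L^\vee$. As $\iota$ is antiholomorphic, pulling
back a harmonic metric by $\iota$ exchanges the roles of $\theta$ and
$\theta^\dagger$ in (\ref{family}). Hence
\begin{equation}
\chi_{L'}(\la;\iota\ga)=\chi_L(\la^{-1};\ga^{-1}).
\label{first}
\end{equation}

(iii) Equation (\ref{slide}) also holds in the deformation of $\CD$. The
nested evaluation there involves the new associator, but equals $e$
modulo $t$. It is therefore $e(u\oti1)$ for an invertible $u\in A'[[t]]$.
We obtain $(\ga^\sharp)^*\,u\,(\iota\ga)^\sharp=u$. Taking traces on
$L'$ and using Proposition~\ref{sharp}(iii) gives
\[ \chi_{L'}(\la;\iota\ga)=\chi_L(\la;\ga^{-1}) \]
as power series at $\la=1$, and hence for all $\la$. Comparison with
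(\ref{first}) proves (\ref{sym}).
\endproof

We now show that (\ref{sym}) bounds the monodromy. The conclusion is
analogous to Deligne's bound for variations of Hodge structure
\cite{Del:fin}. We use Simpson's estimate
\cite{Sim:har}, \cite[Prop.~2.1]{Moc:fam}: for a harmonic bundle of rank
$r$ on a disc of radius $\varrho$, on which the eigenvalues of $\theta$
are bounded by $M$, one has at the centre
\begin{equation}
|\theta|\le C_r(\varrho^{-1}+M).
\label{simpson}
\end{equation}

\begin{lm}\label{estimate}
Fix a punctured sphere $U$, a loop $\beta$ in $U$, and numbers $r,A$.
Let $L$ be a semisimple local system of rank $r$ on $U$ which obeys
(\ref{sym}), and whose eigenvalues $\nu$ around the punctures obey
$|\log|\nu||\le A$. Then the eigenvalues of $\beta$ on $L$ are bounded
by a constant independent of $L$.
\end{lm}
\proof
Constants $C$ below depend only on $U,r,A$. By tameness, $\tr\theta^k$
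lies in the finite-dimensional space of $k$-differentials with poles of
order at most $k$ at the punctures. The eigenvalues of the residues of
$\theta$ are purely imaginary, of absolute value $|\log|\nu||/4\pi$
\cite{Sim:har}. So (\ref{simpson}) gives $\limsup|z||\theta|\le C$ in a
local coordinate at each puncture.

(i) Choose $\la$ in a fixed closed arc of the unit circle on which
$\la^{2k}\ne1$ for $1\le k\le r$. Avoiding finitely many points, we can
assume that $L_\la$ and $L_{1/\la}$ are semisimple. By (\ref{sym}) they
are isomorphic. As $|\la|=1$, the metric $h$ is harmonic for both. We
thus have two harmonic metrics on one flat bundle, given by matrices
$H,H'$ in a flat frame. Put
\[ a=H^{-1}dH,\qquad a'=H'^{-1}dH',\qquad s=H^{-1}H',\qquad
b=s^{1/2}a's^{-1/2}. \]
The harmonic equations are $d*a=d*a'=0$, and $ds=sa'-as$. The forms
$a,b$ are self-adjoint for $H$. Their $(1,0)$-parts are isometrically
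conjugate to $-2\la^{-1}\theta$ and $-2\la\theta$ respectively.

For a function $f$ put $\psi(y)=yf'(y)$. Then
$d\,\tr f(s)=\tr(\psi(s)(a'-a))$. We differentiate again and evaluate in
an $H$-orthonormal eigenbasis of $s$, with eigenvalues $y_1\ge\cdots\ge
y_r>0$. This gives
\begin{equation}
\Delta\,\tr f(s)=\sum_{i,j}\frac{\psi(y_i)-\psi(y_j)}{y_i-y_j}\,
\big|\sqrt{y_i}\,b_{ij}-\sqrt{y_j}\,a_{ij}\big|^2,
\label{bochner}
\end{equation}
where the quotient means $\psi'(y_i)$ if $y_i=y_j$.

(ii) Suppose that $G$ is subharmonic on $U$ and $\limsup|z||dG|\le C$ at
the punctures. Stokes' theorem bounds $\int_U\Delta G$, and also the
total variation of the distribution $\Delta G$ on $\P^1$. Integrating
against the Green function bounds the $L^1$ distance from $G$ to its
mean.

Taking $f(y)=y$ in (\ref{bochner}), and applying the Cauchy-Schwarz
inequality to the terms $i=j$, shows that $\log\tr s$ is subharmonic.
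The same holds on exterior powers. So the preceding remark applies to
$\log\tr\bigwedge^ms$, which differs from $\log(y_1\cdots y_m)$ by a
bounded amount. Fix a disc $D$ relatively compact in $U$. We conclude
that there are numbers $c_i>0$, depending on $L$, such that
$|\log(y_i/c_i)|\le C$ for all $i$ on a subset $D_1$ of at least three
quarters of the area of $D$.

Now take $f(y)=\sum_m\log(y+c_m)$. Then $0<\psi\le r$, and the quotient
in (\ref{bochner}) is
\[ \sum_m\frac{c_m}{(y_i+c_m)(y_j+c_m)}>0. \]
Hence the remark applies to $\tr f(s)$ too. On $D_1$ the quotient is at
least $1/(Cy_i)$ when $y_i\ge y_j$. Moreover,
\[ |\sqrt{y_i}\,b_{ij}-\sqrt{y_j}\,a_{ij}|^2+
|\sqrt{y_j}\,b_{ij}-\sqrt{y_i}\,a_{ij}|^2\ge
\textstyle\frac12y_i|b_{ij}-a_{ij}|^2. \]
Adding the terms $(i,j)$ and $(j,i)$ gives $\int_{D_1}|a-b|^2\le C$.
Therefore $|a-b|\le C$ on a subset $D_2$ of at least half the area of
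$D$.

(iii) Let $D'$ be a slightly larger disc and put $M=\max_{k\le
r}\sup_{D'}|\tr\theta^k|^{1/k}$. By (\ref{simpson}), $|\theta|\le
C(1+M)$ on $D$. Comparing traces of powers of the $(1,0)$-parts of $a$
and $b$, we find on $D_2$ that
\[ |(\la^k-\la^{-k})\,\tr\theta^k|\le C(1+M)^{k-1}. \]
On a finite-dimensional space of holomorphic functions, the supremum
over $D'$ is at most a constant times the supremum over any subset of
half the area of $D$. This follows from compactness of the unit sphere.
Hence $M^k\le C(1+M)^{k-1}$ for some $k\le r$, and so $M\le C$.

All the $\tr\theta^k$ now lie in bounded sets. By (\ref{simpson}),
$\theta$ is bounded along $\beta$. This bounds the $h$-norm of the
monodromy of $d_h+\theta+\theta^\dagger$.
\endproof

\begin{thm}\label{rational}
Let $X_0,\ldots,X_n$ be a finite system. Let $\nu_1,\ldots,\nu_k$ be the
eigenvalues on $X_0\oti\cdots\oti X_n$ of the loops of the probe around
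$z_1,\ldots,z_n$ and $\infty$. Then every eigenvalue $x$ of every
$\beta\in F_n$ is integral over $\Q[\nu_1^{\pm1},\ldots,\nu_k^{\pm1}]$.
\end{thm}
\proof
Extension of scalars along any field automorphism $\sigma$ of $\C$ gives
another finite system. Apply Theorem~\ref{mirror} to it, restrict the
semisimplification to a fixed probe curve, and apply
Lemma~\ref{estimate}. We find that $|\sigma x|$ is bounded in terms of
any upper bound for the $|\log|\sigma\nu_i||$.

Let $Z\subset(\C^\times)^k\times\C$ be the Zariski closure over $\Q$ of
$(\nu_1,\ldots,\nu_k,x)$. The conjugates of this point are the generic
points of $Z$, which are dense in the classical topology. So the
projection $Z\to(\C^\times)^k$ is proper. A proper morphism of affine
varieties is finite, which is the assertion.
\endproof

We return to the category $\CC$ and the isomorphism $\C\cong\Qp$ of
Section~\ref{braid}. The denominators in Theorem~\ref{rational} are not
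explicit, but they are uniform in the following sense.

\begin{prop}\label{uniform}
Fix $n$ and $\beta\in F_{n+1}$. The eigenvalues of $\beta$ on $V\oti
V^{\oti n}\oti X$ are $p$-adically bounded as $X$ ranges over the simple
subquotients of all tensor powers of $V$.
\end{prop}
\proof
Suppose there are such objects $X^{(j)}$ and eigenvalues $x^{(j)}$ with
$|x^{(j)}|_p\to\infty$. Form the ultrapower of $\CC$ along a
non-principal ultrafilter on the indices $j$. It is a rigid braided
category over the ultrapower of $\C$. This field is algebraically closed
of characteristic zero and of the cardinality of the continuum, hence
isomorphic to $\C$.

Let $X$ be the object $(X^{(j)})$. By Lemma~\ref{prelim}(ii), the
objects $V,\ldots,V,X$ form a finite system, and $x=(x^{(j)})$ is an
eigenvalue of $\beta$. Each $\nu_i$ in Theorem~\ref{rational} is
represented by a sequence of eigenvalues of loops around punctures.
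Since $X^{(j)}$ is a subquotient of a tensor power of $V$, these are
$p$-adic units by Lemma~\ref{prelim}(i). The theorem gives one monic
equation for $x$, whose coefficients are Laurent polynomials over $\Q$
in the $\nu_i$. It holds for infinitely many $j$, and bounds
$|x^{(j)}|_p$ for these $j$. This is a contradiction.
\endproof

\section{Energy of $p$-adic local systems}
\label{energy}

Let $K$ be a finite extension of $\Q_p$. Any two ultrametric norms
$N,N'$ on $K^r$ have a common orthogonal basis $e_i$ \cite{GolIwa}. Let
$\delta(N,N')\in\R^r$ list the numbers $\log(N'(e_i)/N(e_i))$ in
decreasing order. The Euclidean length $|\delta|$ makes the set of norms
a complete CAT(0) space, the extended building of $GL_r(K)$. We need two
elementary properties.

\begin{itemize}
\item[(N1)] If $M,M'$ are the midpoints of $[N_0,N_1]$ and
$[N_0',N_1']$, then
\[ 2|\delta(M,M')|\le|\delta(N_0,N_0')+\delta(N_1,N_1')|. \]
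\item[(N2)] If the eigenvalues of $g$ are units, every norm $N$ is
within distance $C_r|\delta(N,gN)|$ of a $g$-invariant norm.
\end{itemize}

For (N1), the first entry of $\delta$ is the logarithm of an operator
norm. In orthogonal bases for the two segments it is a maximum of affine
functions, hence convex. Applying this to all exterior powers shows that
$2\delta(M,M')$ is majorized by the sum on the right. For (N2), the norm
$v\mapsto\max_{0\le j<r}N(g^jv)$ is invariant by the Cayley-Hamilton
theorem.

Call a $K$-local system $L$ on a punctured sphere $U$ {\em elliptic} if
its eigenvalues around the punctures are units. By a {\em norm} on $L$
we mean a locally Lipschitz family $N_z$ of norms on its fibres. For
almost all $z$, the derivative
\[ \delta N(\xi)=\lim_{s\downarrow0}s^{-1}\delta(N_z,N_{z+s\xi}) \]
exists in every direction $\xi$. The energy $\CE(N)$ is the integral
over $U$ of the mean of $|\delta N(\xi)|^2$ over unit vectors $\xi$. It
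is conformally invariant. Let $\CE(L)$ be its infimum.

We shall use the following operation, which we call {\em capping}.
Suppose that $N$ has energy at most $E$ on a round annulus of modulus
$T$, around which the monodromy has unit eigenvalues. On some concentric
circle, the integral of the squared angular derivative is $O(E/T)$. By
(N2), the norms on this circle are within $O(\sqrt{E/T})$ of an
invariant norm. Coning off along geodesics, we can replace either side
of the circle by a punctured disc, on which the norm has energy $O(E/T)$
and is constant near the puncture. In particular, $\CE(L)$ is approached
by norms which are constant near the punctures.

\begin{lm}\label{minimizing}
Let $L$ be elliptic.

{\rm (i)} If each member of a fixed finite set of generators of
$\pi_1(U)$ moves a given norm on the fibre by at most $B$, then
$\CE(L)\le CB^2$, with $C$ depending only on $U$, the generators and the
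rank.

{\rm (ii)} If $\CE(N_j)\to\CE(L)$ then $\delta N_j$ converges in $L^2$,
to a limit $\delta_L$ independent of the sequence.

{\rm (iii)} The list $\delta_L$ is unchanged by extension of $K$, and is
the union of the lists of the composition factors of $L$.
\end{lm}
\proof
(i) Near each puncture use an invariant norm given by (N2). Triangulate
the remaining compact surface, use the given norm at the interior
vertices, and extend by geodesic coning.

(ii) Apply (N1) to the pointwise midpoint of two norms. The
parallelogram law gives
\[ \|\delta N-\delta N'\|_{L^2}^2\le2\CE(N)+2\CE(N')-4\CE(L). \]

(iii) Extension of scalars embeds the building isometrically as a convex
subset of the larger one, and projection onto this subset does not
increase energy. Passing to the associated graded of a filtration does
not increase energy either. Conversely, take norms on the composition
factors which are constant near the punctures. On a finite trivializing
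cover of $U$ their direct sum has bounded image. The transition matrices
of $L$ are block triangular, and rescaling the blocks makes their
off-diagonal parts arbitrarily small. Matrices sufficiently close to $1$
fix every norm in a given bounded set. So the same local formulae define
a norm on $L$, with the same derivative. Now use (ii).
\endproof

We quote the existence theorem for pluriharmonic maps to buildings. It
is due to Gromov and Schoen \cite{GroSch} in the compact case, and we
use the quasi-projective version of \cite{BDDM}.

\begin{itemize}
\item[(H)] After enlarging $K$, a semisimple $K$-local system on a
smooth quasi-projective variety has a locally Lipschitz pluriharmonic
norm of logarithmic energy growth. Outside a closed null set it is
locally diagonal in a flat basis, with $d\log N(e_i)={\rm Re}\,\eta_i$
for holomorphic one-forms $\eta_i$. The sums $\sum_i\eta_i^k$ extend to
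holomorphic symmetric differentials on the whole variety. The
restriction of the norm to any algebraic curve is harmonic, of
logarithmic energy growth.
\end{itemize}

The theorem in \cite{BDDM} is formulated for semisimple groups. One
applies it to the semisimple part of the algebraic monodromy group,
treats the centre by abelian Hodge theory, and maps the building to the
space of norms. See \cite{BBT} for the language of norms. On a curve
where the local system is elliptic, logarithmic energy growth means
finite energy. The harmonic norm then minimizes energy, because the
punctures have zero capacity.

For an elliptic $L$ on $U$, we apply (H) to $L^{\rm ss}$ and put
\[ Q_k(L)=\sum_i\eta_i^k,\qquad k\ge1. \]
The list $\delta_L(\xi)$ consists of the ${\rm Re}\,\eta_i(\xi)$. Hence
$Q_k(L)$ is $2^k$ times the $k$-th Fourier coefficient, in the angle of
$\xi$, of the sum of the $k$-th powers of this list. By
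Lemma~\ref{minimizing}, $Q_k(L)$ is well defined for local systems over
$\Qp$ and is additive in exact sequences. Since $|Q_k|^{2/k}$ is
subharmonic, we have
\begin{equation}
|Q_k(L)(z)|\le C_{r,k}\,\CE(L)^{k/2}\varrho^{-k}
\label{meanvalue}
\end{equation}
whenever the disc of radius $\varrho$ about $z$ lies in $U$.

\begin{prop}\label{collide}
Let $L$ be a local system over $\Qp$ on $Y_{n+1}$, on which every simple
loop of the probe has unit eigenvalues. Consider $Q_k$ for its
restrictions to the probe curves.

{\rm (i)} It depends holomorphically on the punctures.

{\rm (ii)} Let some of the punctures, possibly including $\infty$, have
positions $\eps w_j$ in a M\"obius coordinate $w$, the others being
fixed away from $w=0$. As $\eps\to0$, $Q_k$ converges locally uniformly
to $Q_k(L_{\rm out})$. Here $L_{\rm out}$ is obtained by restricting to
the complement of a small disc about $w=0$ and treating this disc as one
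puncture.
\end{prop}
\proof
We first note that convergence of the lists $\delta$ in $L^2_{\rm loc}$,
with bounded energy, implies locally uniform convergence of $Q_k$.
Indeed, it gives convergence almost everywhere along subsequences, and
(\ref{meanvalue}) gives a normal family.

(i) Nearby probe curves are related by diffeomorphisms $C^1$-close to
the identity. These carry minimizing norms to nearly minimizing ones, so
$Q_k$ is continuous by Lemma~\ref{minimizing}(ii). On almost every probe
curve it is the restriction of the holomorphic differential which (H)
gives for $L^{\rm ss}$ on $Y_{n+1}$. By continuity this holds on every
probe curve.

(ii) We may keep $\arg\eps$ bounded. Write $L_\eps$ for the local system
on the probe curve. Restricting to the small disc and rescaling by
$\eps^{-1}$ gives a local system $L_{\rm in}$, with punctures at the
$w_j$ and at $\infty$. Both $L_{\rm out}$ and $L_{\rm in}$ are elliptic.

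Take nearly minimizing norms on them which are constant near the
punctures. At the two ends of the connecting annulus we have norms
invariant under its monodromy. The geodesic between them consists of
invariant norms, and traversing it across the annulus costs energy
$O(1/|\log|\eps||)$. Thus
\[ \limsup\CE(L_\eps)\le\CE(L_{\rm out})+\CE(L_{\rm in}). \]
Conversely, take norms on $L_\eps$ of energy $\CE(L_\eps)+o(1)$ and cap
them on both sides in the annulus $|\eps|^{2/3}<|w|<|\eps|^{1/3}$. This
gives norms on $L_{\rm out}$ and $L_{\rm in}$ of total energy at most
$\CE(L_\eps)+o(1)$. Both families must therefore be minimizing. By
Lemma~\ref{minimizing}(ii) and its proof,
$\delta_{L_\eps}\to\delta_{L_{\rm out}}$ in $L^2_{\rm loc}$.
\endproof

\section{Integrality and its consequences}
\label{integrality}

Let a group act on an object $W$ of $\CC$. In a composition series
compatible with the action, the factors have the form $X\oti S$, with
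$X$ simple in $\CC$ and $S$ an irreducible representation. We put
\[ \langle W\rangle=\sum d(X)\,[S], \]
summed over these factors. This is a positive combination of irreducible
representations, of total dimension $d(W)$. It is additive in exact
sequences and compatible with restriction to subgroups. Also $\langle
W\oti U\rangle=d(U)\langle W\rangle$ if the group acts trivially on $U$.
For an R-matrix it is just the class of the underlying representation.
We extend $Q_k$ linearly to such combinations.

\bigskip\noindent{\bf Proof of Theorem~\ref{main}\quad}
Fix $k\ge1$. For distinct non-zero $u_1,\ldots,u_n$, consider
$V^{\oti(n+1)}$ on the probe curve with punctures $z_j=1/u_j$. By
Lemma~\ref{prelim}(i), all simple loops have unit eigenvalues. Define
\[ \Phi_n(u_1,\ldots,u_n)\,dz^k=
d(V)^{-n-1}\,Q_k\langle V^{\oti(n+1)}\rangle\big|_{z=0}. \]
We have $\Phi_0=0$, since there is then no monodromy.

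(i) {\em The $\Phi_n$ are given by one polynomial in the power sums.}
By Proposition~\ref{collide}(i), $\Phi_n$ is holomorphic. It is
homogeneous of degree $k$, by rescaling $z$. It is symmetric because all
the punctures carry the same object, so that the braids permuting them
identify the local systems.

By Proposition~\ref{collide}(ii), $\Phi_n$ has a finite limit as $u_i\to
u_j$ or $u_i\to0$ with the other variables fixed. The theorems of
Riemann and Hartogs extend it to $\C^n$, and it is a polynomial by
homogeneity. When $u_n\to0$, the last puncture merges with $\infty$ and
the remaining loops act trivially on the last tensor factor. Hence
\[ \Phi_n(u_1,\ldots,u_{n-1},0)=\Phi_{n-1}(u_1,\ldots,u_{n-1}). \]
Symmetric polynomials of fixed degree with this property are given by a
polynomial in the sums $\sum_ju_j^i$, $i\le k$, which is independent of
$n$. In particular, for distinct non-zero $u_1,\ldots,u_n,v$,
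\begin{equation}
m\longmapsto\Phi_{n+m}(u_1,\ldots,u_n,\underbrace{v,\ldots,v}_m)
\label{poly}
\end{equation}
is a polynomial function of the integer $m\ge0$.

(ii) {\em The function (\ref{poly}) is bounded.} Fix the curve $U$ with
punctures $1/u_1,\ldots,1/u_n,1/v$ and $\infty$. By
Proposition~\ref{collide}(ii), the value of (\ref{poly}) is that of
\[ d(V)^{-n-m-1}\,Q_k\langle V\oti V^{\oti n}\oti V^{\oti m}\rangle \]
at $z=0$, where now the single puncture $1/v$ carries $V^{\oti m}$.
This is a combination of the numbers $Q_k(S)(0)$, for irreducible
representations $S$ of $F_{n+1}$, with positive coefficients of sum at
most $1$.

Filter $V^{\oti m}$ by simple objects $X$. Each $S$ is then a
composition factor of some $\End(V^{\oti(n+1)}\oti X)$. By
Lemma~\ref{prelim}(ii), its dimension is at most a number $r$
independent of $m$. Fix generators of $F_{n+1}$, closed under inversion.
By Proposition~\ref{uniform}, the eigenvalues on $S$ of all words of
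length at most $r^2$ are bounded independently of $m$ and $S$.

Over a non-archimedean field, the joint spectral radius of a finite set
of $r\times r$ matrices is the maximum of $|x|^{1/\ell}$ over the
eigenvalues $x$ of words of length $\ell\le r^2$ \cite{Bre}. So the
joint spectral radii of our generators on the $S$ are all less than one
constant $J$. Starting from any norm $N$ on $S$, put
\[ N'(y)=\sup_wJ^{-|w|}N(wy), \]
the supremum being over all words $w$ in the generators. Each generator
has operator norm at most $J$ for $N'$. Lemma~\ref{minimizing}(i) now
bounds $\CE(S)$, and (\ref{meanvalue}) bounds $Q_k(S)(0)$, independently
of $m$ and $S$.

(iii) {\em The probe groups are bounded.} A bounded polynomial is
constant. Comparing $m=1$ and $m=0$ in (\ref{poly}) gives
\[ \Phi_{n+1}(u_1,\ldots,u_n,v)=\Phi_n(u_1,\ldots,u_n). \]
By induction all $\Phi_n$ vanish, for every $k$. Translating $z$, we see
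that $Q_k\langle V^{\oti(n+1)}\rangle=0$ identically. At a general point
this says that $\sum_jw_j\eta_j^k=0$ for all $k\ge1$, where the $\eta_j$
are the forms of the composition factors and the weights $w_j$ are
positive. By the Vandermonde determinant, all $\eta_j$ vanish.

The harmonic norm on each composition factor is therefore constant, so
$F_n$ preserves a norm on it. These factors include all those of
$\End(V^{\oti(n+1)})$, since an element of the group algebra which kills
them acts nilpotently on $V^{\oti(n+1)}$. A finitely generated block
triangular group with bounded diagonal blocks is bounded, as one sees by
rescaling the blocks. So $\rho_{n+1}(F_n)$ is bounded.

(iv) Since $P_{n+1}=F_nP_n$, and a product of two bounded sets is
bounded, induction shows that every $\rho_n(P_n)$ is bounded. So is
$\rho_n(B_n)$, because $P_n$ has finite index. All eigenvalues are thus
$p$-adic units, and Lemma~\ref{prelim}(iii) completes the proof.
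\endproof

We spell out what this means for solutions of the QYBE. Their {\em braid
character} is the collection of traces of $\rho_n(\beta)$ on $V^{\oti
n}$, for all $n$ and $\beta$. It determines the semisimplified
representations. For related notions of equivalence see \cite{MarRow}.

\begin{prop}
Let $R$ be a dualizable solution of the QYBE.

{\rm (i)} Suppose that the eigenvalues of $PR$ are algebraic units, for
example roots of unity. Then each $\rho_n^{\rm ss}$ is conjugate to a
representation over the ring of integers of a number field. Its image is
finite if and only if all its Galois conjugates are unitarizable.

{\rm (ii)} Suppose that $R$ depends rationally, with complex
coefficients, on $q$ and on further parameters, and that each eigenvalue
of $PR$ is a root of unity times an integer power of $q$. Then every
$\tr\rho_n(\beta)$ is a Laurent polynomial in $q$ alone, with algebraic
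integer coefficients.

{\rm (iii)} The dualizable solutions with a given characteristic
polynomial of $PR$ have only finitely many braid characters.
\end{prop}
\proof
(i) The traces are algebraic integers. A semisimple representation of a
finitely generated group with this property is defined over the integers
of a number field \cite{Bass}. Its image is discrete in the product over
the archimedean places, hence finite exactly when it is bounded at all
of them.

(ii) Embed the field of rational functions in $\C$ and apply
Theorem~\ref{main}. A trace is algebraic over $\Q(q)$ and rational in
the parameters, so it lies in $\overline\Q(q)$. It is integral over
$\overline\Z[q^{\pm1}]$, which is integrally closed.

(iii) These solutions form an algebraic variety, with finitely many
connected components. On each of them a trace is a regular function
taking countably many values, hence constant.
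\endproof

The Alexander-Conway solution and its twisted variant in \cite{MaPla}
have eigenvalues $q$ and $-q^{-1}$, and for them part (ii) recovers the
integrality given by the Hecke algebra. It applies equally to any other
dualizable family with eigenvalues of this kind, whether or not
superization relates it to a Lie superalgebra. We note finally that the
theorem concerns the braid representations themselves. The link
invariants also involve the weights of a quantum trace, whose
integrality we have not proved. The restriction to characteristic zero
enters through the Hodge theory used for Proposition~\ref{uniform}.

\end{document}
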